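# On the Approximability and the Extension Complexity of Minimum Chordal Completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum chordal completion problem (MCCP), or minimum fill-in problem, asks for the fewest edges whose addition makes a graph chordal. We prove that approximating it within any constant factor is NP-hard, even on graphs of maximum degree three. The same holds for the number of nonzeros and the operation count of a sparse Cholesky factorization. The proof builds on the recent hardness of uniform sparsest cut. We also determine the size of exact linear programming formulations. If a graph has $n$ vertices and optimum at most $k$, then the convex hull of its minimum chordal completions has an extended formulation of size $(2+n/\sqrt k)^{O(\sqrt k)}$. We show unconditionally that this is optimal, up to the constant in the exponent, for $\sqrt k\le n\le k^{O(1)}$.

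**Key words:** Networks/graphs; Computational complexity; Programming: Integer: Extended formulations

## 1. Introduction

A graph is *chordal* if it has no induced cycle on four or more vertices. In the *minimum chordal completion problem* (MCCP), one seeks a smallest set of edges whose addition to a given graph $G$ makes it chordal. The added edges model the fill created by Gaussian elimination on a sparse symmetric matrix. The problem is NP-hard (Yannakakis 1981), so it is solved either by ordering heuristics or by exact methods of exponential cost. This paper studies the limits of both.

Agrawal et al. (1993) analyzed nested dissection and obtained a polylogarithmic ratio for the total number of edges on graphs of bounded degree. Natanzon et al. (2000) obtained such a ratio for the number of added edges. For general graphs with optimum $k$, they gave a solution with $8k^2$ added edges. Whether a constant ratio is possible has remained open. Wu et al. (2014) excluded it under the Small Set Expansion Hypothesis. Assuming only $\mathrm P\neq\mathrm{NP}$, the strongest result we know of excludes an approximation scheme (Cao and Sandeep 2016).

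Recently, OpenAI (2026a) proved that uniform sparsest cut is NP-hard to approximate within any constant. Bonnet (2026) deduced the same for treewidth, interval completion, and related parameters. His instances give no gap for the MCCP, because they consist of many large expanders whose internal fill dominates the objective.

On the exact side, Bergman et al. (2016) studied the polytope of chordal completions, found several families of facets, and used them in a branch-and-cut method. Fomin and Villanger (2013) gave an algorithm with running time $2^{O(\sqrt k\log k)}+n^{O(1)}$. The conditional lower bounds of Bliznets et al. (2016) and of Cao and Sandeep (2016) address the square root in this exponent, but not the logarithm. Those that rest on the Exponential Time Hypothesis have also lost their basis with its announced refutation (OpenAI 2026b), which adds to the interest of unconditional bounds.

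**Our Contributions.** Our first result, Theorem 1, is that the MCCP has no constant-factor approximation unless $\mathrm P=\mathrm{NP}$. We start from the instances of OpenAI (2026a), and we take from Bonnet (2026) the use of a Cartesian power and of expanders. What we add is control of the total fill: the expanders are sized by degree, and the fill decays geometrically along the levels of the power.

Our second result determines the worst-case size of a linear description of the minimum chordal completions, with auxiliary variables allowed. Theorem 2 gives a formulation and an algorithm of complexity $(2+n/\sqrt k)^{O(\sqrt k)}$. Theorem 3 gives a matching lower bound on the formulation size. Thus the logarithm in $\sqrt k\log k$ is unavoidable for such formulations.

The construction behind Theorem 3 also encodes a 3-SAT formula with $N$ clauses as an instance with $k=O((N/\log N)^2)$ (Theorem 4). We do not obtain a lower bound on the running time of general algorithms.

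**Organization of the Paper.** Notation is fixed in §2. We prove inapproximability in §3, present the formulation in §4, and prove its optimality in §5. In §6 we relate the MCCP to constraint satisfaction. Two longer proofs are in the supplement.

## 2. Notation and Terminology

Input graphs $G=(V,E)$ are simple and connected. For $S\subseteq V$, let $N_G(S)$ be the set of vertices outside $S$ with a neighbor in $S$, and let $\partial_G S$ be the set of edges with exactly one end in $S$. We write $N_G[v]=N_G(v)\cup\{v\}$. Other symbols are local to each section.

A *chordal completion* is a set $F$ of non-edges such that $G+F$ is chordal. It is *minimal* if no proper subset is a chordal completion. We denote the minimum size of a chordal completion by $\operatorname{fill}(G)$. Let $P^*(G)$ be the convex hull of the characteristic vectors of the minimum chordal completions. It is the optimal face of the polytope of Bergman et al. (2016).

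The *extension complexity* $\operatorname{xc}(P)$ of a polytope $P$ is the least number of inequalities in a linear system whose solution set maps affinely onto $P$. It does not increase when one passes to a face or an affine image.

Let $\sigma$ be an ordering of $V$. For $v\in V$, let $T(v)$ be the component containing $v$ in the subgraph induced by $v$ and the earlier vertices, and put $\delta_\sigma(v)=|N_G(T(v))|$. The graph $G_\sigma$ joins each $v$ to $N_G(T(v))$. We use three standard facts (Rose et al. 1976).

* **(F1)** $G_\sigma$ is a chordal supergraph of $G$. The later neighbors of $v$ in it form the clique $N_G(T(v))$, so it has $\sum_v\delta_\sigma(v)$ edges.
* **(F2)** If $F$ is a minimal chordal completion and $R$ is a clique of $G$, then $G+F=G_\sigma$ for some $\sigma$ that ends with $R$.
* **(F3)** If $C$ is a connected set in a chordal graph and $N(C)$ is a clique, then some vertex of $C$ is adjacent to all of $N(C)$.

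In a Cholesky factorization, $\sum_v\delta_\sigma(v)$ counts the off-diagonal nonzeros of the factor, and $\sum_v\delta_\sigma(v)^2$ is the operation count up to a constant factor.

## 3. Inapproximability of the MCCP

We use two known results. The first is the hardness theorem of OpenAI (2026a), in the form given by Bonnet (2026, Lemma 3).

**Lemma 1.** *Let $\eta=1/40000$. For every integer $h\ge1$ there is an integer $W\ge1$ and a polynomial-time map from 3-CNF formulas to graphs $J$ with $\nu\ge2$ vertices and nonnegative rational edge weights $w$ of total at most $W$, such that:*

*a. if the formula is satisfiable, some set $S^*$ has $\eta\nu\le|S^*|\le(1-\eta)\nu$ and $w(\partial S^*)\le1$;*

*b. otherwise, $w(\partial S)\ge h|S|(\nu-|S|)/\nu^2$ for all $S\subseteq V(J)$.*

**Lemma 2** (Bonnet 2026, Lemma 5). *There are constants $c\ge1$ and $0<\gamma\le1$ with the following property. For every $b\ge1$ one can construct, in time polynomial in $b$, a graph of maximum degree three with at most $cb$ vertices, at least $b$ of them of degree two, in which $|\partial S|\ge\gamma|S|$ whenever $S$ contains at most half of the vertices.*

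**Theorem 1.** *Fix $\alpha\ge1$. Given a graph $G$ of maximum degree three and a positive integer $\kappa$, it is NP-hard to distinguish the following cases:*

*a. some ordering $\sigma$ has $\max_v\delta_\sigma(v)\le\kappa$ and $\sum_v\delta_\sigma(v)\le\kappa^2$;*

*b. every chordal supergraph of $G$ has a clique with at least $\alpha\kappa$ vertices.*

*Proof.* Apply Lemma 1 with $h\ge176\alpha/(\gamma\eta^2)$. Put $q=1-\eta$, and fix an integer $d\ge1$ such that
$$12c^2d^2W^2q^d/\eta\le1. \tag{1}$$

*Construction.* Consider the $n=\nu^d$ tuples in $V(J)^d$. Join two tuples if they differ in exactly one coordinate and the two entries there form an edge $e$ of $J$. Give this edge the weight $w(e)/\nu^{d-1}$. The total weight is at most $dW$, and each weighted degree is at most $dW2^{1-d}$.

Let $s=dWn^2$. Form a multigraph $M$ by replacing each edge of weight $a$ with $\lfloor sa\rfloor$ *regular* edges, and then adding one *extra* edge between every two tuples. Then
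$$\deg_M(x)\le3dW2^{-d}s\quad\text{for all }x,\qquad \sum_x\deg_M(x)\le4dWs. \tag{2}$$

Replace each tuple $x$ with a graph $F_x$ from Lemma 2, using $b=\deg_M(x)$. For each edge $xy$ of $M$, join a vertex of degree two in $F_x$ to one in $F_y$, using no vertex twice. These two vertices are the *ports* of the edge. The result is $G$, and we set $\kappa=4s/\eta^2$. Since $d$ is constant, the construction takes polynomial time.

*Satisfiable formulas.* A *$j$-cell* is a set of tuples obtained by prescribing, for each of the first $j$ coordinates, a side of the cut $S^*$. A $j$-cell $C$ contains a fraction $\mu(C)\le q^j$ of the tuples. A regular edge has *level* $j<d$ if it changes coordinate $j+1$ across the cut. All other regular edges have level $d$.

Let $\sigma$ list the non-ports first, then the ports of levels $d,d-1,\dots,0$, and finally the ports of the extra edges.

A non-port $v\in F_x$ has $\delta_\sigma(v)\le|F_x|\le s$. By (1) and (2), the non-ports contribute at most $\sum_x|F_x|^2\le s^2$ in total.

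Let $v$ be a port of level $j$. Both ends of its edge lie in one $j$-cell $C$. Every edge of $M$ that leaves $C$ is extra or has level below $j$, so both of its ports come after $v$. Hence $T(v)$ and its neighbors lie in $\bigcup_{x\in C}F_x$. Each vertex of $N_G(T(v))$ is therefore a port of one of the following.

* A level-$j$ edge inside $C$. There are at most $s\mu(C)$ of these if $j<d$, and at most $sdW\mu(C)/\eta$ if $j=d$.
* A regular edge leaving $C$. There are at most $sj\mu(C)/\eta$ of these.
* An extra edge. There are at most $n^2$ of these.

For the first two counts, fix the coordinate that changes. The other coordinates can be chosen in $\mu(C)\nu^{d-1}$ ways if $C$ does not restrict that coordinate, and in at most $\mu(C)\nu^{d-1}/\eta$ ways if it does. It follows that
$$\delta_\sigma(v)\le 2n^2+\begin{cases}2s(j+1)q^j/\eta,& j<d,\\ 4sdWq^d/\eta,& j=d.\end{cases}$$
Ports of extra edges have $\delta_\sigma(v)\le2n^2$. By (1) and $(j+1)q^j\le1/\eta$, all these values are at most $\kappa$.

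There are at most $2s$ ports of each level $j<d$, at most $2dWs$ ports of level $d$, and at most $4dWs$ ports overall. Therefore
$$\sum_v\delta_\sigma(v)\le s^2+8s^2+\frac{4s^2}{\eta}\sum_{j\ge0}(j+1)q^j+\frac{8d^2W^2q^d}{\eta}s^2\le\Big(10+\frac4{\eta^3}\Big)s^2\le\kappa^2 .$$

*Unsatisfiable formulas.* Let $U$ contain a fraction $p$ of the tuples. A *line* is a copy of $J$ obtained by fixing all coordinates but one. Let $p_\lambda$ be the fraction of line $\lambda$ that lies in $U$. The extra edges make up for the rounding, so Lemma 1 gives
$$|\partial_MU|\ge\frac{hs}{\nu^{d-1}}\sum_\lambda p_\lambda(1-p_\lambda)\ge hs\,p(1-p). \tag{3}$$
The last step is the Efron–Stein inequality $\operatorname{Var}f\le\sum_i\mathbb E[\operatorname{Var}_if]$ for the indicator $f$ of $U$, where $\operatorname{Var}_i$ is the variance in coordinate $i$. In particular, $|F_x|\ge\deg_M(x)\ge hs/(2n)$.

Give each vertex of $F_x$ the mass $1/(n|F_x|)\le2/(hs)$, so that the total mass is one. Let $H$ be a chordal supergraph of $G$. A centroid of a clique tree of $H$ is a clique $K$ such that each component of $H-K$ has mass at most $1/2$. Some union $S$ of these components and of single vertices of $K$ has mass in $[1/3,2/3]$. Every edge of $\partial_GS$ meets $K$, so $|\partial_GS|\le3|K|$.

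Let $U$ be the set of tuples $x$ for which $S$ contains more than half of $F_x$. By Lemma 2, the sets $S$ and $\bigcup_{x\in U}F_x$ differ in at most $3|K|/\gamma$ vertices. Each vertex is a port of at most one edge, so
$$|\partial_MU|\le3|K|+3|K|/\gamma\le6|K|/\gamma .$$
If $|K|\le\gamma hs/36$, the masses of the two sets differ by at most $1/6$. Then $p(1-p)\ge5/36$, and (3) yields $|K|\ge5\gamma hs/216$. In either case, $|K|\ge\gamma hs/44\ge\alpha\kappa$. ∎

**Corollary 1.** *Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm approximates the MCCP within a constant factor, even on graphs of maximum degree three. The same holds for minimizing $\sum_v\delta_\sigma(v)$ or $\sum_v\delta_\sigma(v)^2$.*

*Proof.* In case (a), the three optima are at most $\kappa^2$, $\kappa^2$, and $\kappa^3$. In case (b), each $G_\sigma$ has a clique with $\omega\ge\alpha\kappa$ vertices, and this clique contains at most $3\omega/2$ edges of $G$. For $\alpha\ge8$, the first two optima are then at least $\omega(\omega-4)/2\ge\alpha^2\kappa^2/4$. The third is at least $\sum_{i<\omega}i^2=\Omega(\alpha^3\kappa^3)$. ∎

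## 4. Extended Formulation for the MCCP

Like Fomin and Villanger (2013), we list candidate cliques and then apply the dynamic program of Bouchitté and Todinca (2001). Their listing is preceded by a branching step. Ours is direct, which gives the sharper dependence on $n$.

**Lemma 3.** *Let $F$ be a minimal chordal completion and $S$ a clique of $H=G+F$. Then $G-S$ and $H-S$ have the same components, and $N_G(C)=N_H(C)$ for each component $C$.*

*Proof.* Keep only those edges of $H$ that lie inside $S$, or inside $C\cup N_G(C)$ for a component $C$ of $G-S$. The resulting graph contains $G$. It is chordal, since it is obtained by gluing chordal graphs along cliques. By minimality it equals $H$. ∎

**Lemma 4.** *Given a graph $G$ with $n$ vertices and $k\ge1$, one can list in time $(2+n/\sqrt k)^{O(\sqrt k)}$ a family $\mathcal F$ of vertex sets that contains every maximal clique of $G+F$, for every minimal chordal completion $F$ with $|F|\le k$.*

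*Proof.* Put $s=\lceil\sqrt k\rceil$. There are $(2+n/\sqrt k)^{O(\sqrt k)}$ vertex sets of size at most $2s$, and this bound absorbs polynomial factors in $n$. It therefore suffices to recover each such clique in polynomial time from $G$ and a constant number of these sets.

Let $H=G+F$, and let $X$ be the set of vertices incident with more than $s$ edges of $F$. Then $|X|\le2s$. We may assume $X\ne V$. Put $H'=H-X$.

We first recover any maximal clique $Q\ne V\setminus X$ of $H'$. Choose a component $C$ of $H'-Q$ for which $S=N_{H'}(C)$ is largest. By (F3), some $b\in C$ is adjacent in $H'$ to all of $S$. Since $Q$ is maximal, there is a vertex $a\in Q\setminus S$, and $S=N_{H'}(a)\cap N_{H'}(b)$. As $a,b\notin X$, the set $S$ consists of $(N_G(a)\cap N_G(b))\setminus X$ and at most $2s$ further vertices.

If $|Q\setminus S|\le s$, we specify $Q\setminus S$ directly. Otherwise, take $Z\subseteq Q\setminus S$ with $|Z|=s+1$. Then
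$$Q=\{u\notin X:\ |N_G[u]\cap(S\cup Z)|>|S|\}.$$
Indeed, a vertex of $Q$ is nonadjacent in $G$ to at most $s$ other vertices of $Q$. A vertex of $H'-Q$ has at most $|S|$ neighbors in $Q$, by the choice of $C$.

Now let $\Omega$ be a maximal clique of $H$, and let $Q\supseteq\Omega\setminus X$ be a maximal clique of $H'$. If $Q\subseteq\Omega$, then $\Omega=Q\cup(\Omega\cap X)$. Otherwise, $Q\setminus\Omega$ lies in one component $D$ of $H-\Omega$. The set $Y=N_H(D)$ contains $\Omega\setminus X$, and $Y\ne\Omega$ by (F3).

Let $D'$ be the component of $H-Y$ that contains $\Omega\setminus Y$. It is disjoint from $Q$, since $Q\subseteq Y\cup D$. By Lemma 3, it is a component of $G-Y$ with $N_G(D')=Y$. Hence $D'$ is a component of $G-(Q\cup(Y\cap X))$, which we specify by one of its vertices. Finally, $\Omega=N_G(D')\cup(\Omega\cap X)$. ∎

**Theorem 2.** *Given a graph $G$ with $n$ vertices and $k\ge1$, one can decide whether $\operatorname{fill}(G)\le k$ in time $(2+n/\sqrt k)^{O(\sqrt k)}$. If so, one can construct an extended formulation of $P^*(G)$ within the same bound on time and size.*

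*Proof.* A *state* is $V$ or a component of $G-\Omega$ for some $\Omega\in\mathcal F$. A *transition* $\tau$ at state $C$ is a set $\Omega\in\mathcal F$ with $N_G(C)\subsetneq\Omega\subseteq C\cup N_G(C)$. Its *children* are the components of $G[C\setminus\Omega]$, which are states. It adds the set $F_\tau$ of non-edges inside $\Omega$ that have an end in $C$.

A *derivation* chooses a transition at $V$ and, recursively, at every child. It visits no state twice and adds no pair twice. The pairs it adds form a chordal completion, since the resulting graph is obtained by gluing cliques along cliques.

Conversely, every minimal chordal completion $F$ with $|F|\le k$ has a derivation. At state $C$, use (F3) to choose a maximal clique of $G+F$ that contains $N_G(C)$ and meets $C$. By Lemmas 3 and 4, this clique is a transition, and every edge of $F$ with an end in $C$ either lies in $F_\tau$ or has an end in a child.

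Compute, in order of increasing $|C|$,
$$\operatorname{val}(C)=\min_{\tau\text{ at }C}\Big(|F_\tau|+\sum_{C'\text{ child of }\tau}\operatorname{val}(C')\Big).$$
Then $\operatorname{fill}(G)\le k$ if and only if $\operatorname{val}(V)\le k$. In that case, keep only the transitions that attain a finite minimum. The remaining derivations produce exactly the minimum chordal completions. Following Martin et al. (1990), consider the system
$$\sum_{\tau\text{ at }C}y_\tau=\mathbb 1[C=V]+\sum_{\tau\text{ with child }C}y_\tau\ \ \text{ for all states }C,\qquad y\ge0,\qquad x_f=\sum_{\tau:\,f\in F_\tau}y_\tau .$$
Every remaining derivation gives a solution. Given any solution, build a random derivation by choosing $\tau$ at each visited state with probability proportional to $y_\tau$. By induction on decreasing $|C|$, each $\tau$ is used with probability $y_\tau$. So $x$ is the mean of a random minimum completion, and $x\in P^*(G)$. ∎

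## 5. Lower Bound on the Size of Formulations

We construct graphs whose minimum completions must select one vertex on each of $r$ long paths. Although there are $r^{\Omega(r)}$ selections, each costs only $O(r^2)$ edges.

A *splitting instance* consists of an integer $\ell\ge1$, a multigraph $J$ without isolated nodes that is properly colored with colors $1,\dots,7$, and a list of *labels*. A *splitting* $z$ assigns to the two ends of each edge $e=cc'$ nonnegative integers with $z(c,e)+z(c',e)=\ell$. A label belongs to a node $c$. It is a nonempty set of conditions of the form $z(c,e)\ge j$, with $1\le j\le\ell$, on distinct edges $e$ at $c$. The label is *active* if at least one of its conditions holds. Let $\operatorname{act}(z)$ be the number of active labels.

**Example 1.** Take the $\ell$ labels $\{z(c,e)\ge j,\ z(c,e')\ge j\}$ for $j=1,\dots,\ell$. Exactly $\max\{z(c,e),z(c,e')\}$ of them are active.

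Suppose that $J$ has $\nu$ nodes, $r$ edges, and maximum degree $\Delta$, and that each edge appears in at most $L_0$ labels. Put
$$L=L_0+4\ell^2,\qquad t=18\Delta+L,\qquad \rho=r+3tL .$$
Let $\Phi$ be the least number of edges in a chordal supergraph of the line graph of $J$, and put
$$M_0=\binom{8\rho}2+\nu\Big(\binom t2+7t\rho\Big)+r\,(2\ell+2t\ell^2+2t+8\rho)+\Phi .$$

**Proposition 1.** *One can construct in polynomial time a graph $G$ with $8\rho+\nu t+r(\ell+1)$ vertices, containing disjoint paths $P_e$ with $\ell+1$ vertices for $e\in E(J)$, such that:*

*a. $|E(G)|+\operatorname{fill}(G)=M_0+t\min_z\operatorname{act}(z)$, which is $O(\rho^2+\nu t\rho)$;*

*b. every minimum chordal completion has exactly $\Phi$ edges between different paths, and they join* selected *vertices, one on each path;*

*c. if there are no labels, then every choice of one vertex per path, joined according to any minimum chordal supergraph of the line graph of $J$, occurs in a minimum chordal completion.*

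The proof is in §A.1. We also need the correlation polytope $\operatorname{COR}(N)=\operatorname{conv}\{yy^{\mathsf T}:y\in\{0,1\}^N\}$. Its extension complexity is $2^{\Omega(N)}$ (Fiorini et al. 2015).

**Theorem 3.** *There is a constant $c>0$ such that, for all sufficiently large $k$ and all $n\ge\sqrt k$, some graph $G$ with at most $n$ vertices and $\operatorname{fill}(G)\le k$ satisfies*
$$\operatorname{xc}(P^*(G))\ge\big(2+\min\{n,k\}/\sqrt k\,\big)^{c\sqrt k}.$$

*Proof.* Let $\ell=2^\beta-1$ be the largest number of this form with $\ell\le\min\{n/\sqrt k,\,k^{1/10}\}$. For a small constant $\varepsilon>0$, let $r$ be the largest multiple of $\ell^4$ that is at most $\varepsilon\sqrt k$. Let $J$ be the complete bipartite graph with $\ell^2$ nodes per side, each edge repeated $r/\ell^4$ times. Use no labels.

Here $\Delta=r/\ell^2$ and $L=4\ell^2$, so $\rho$ and $\nu t$ are $O(r)$. The graph $G$ of Proposition 1 has $O(r\ell)$ vertices and $\operatorname{fill}(G)=O(r^2)$. These are at most $n$ and $k$ when $\varepsilon$ is small.

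Fix a minimum chordal supergraph $H$ of the line graph of $J$. It has a clique $K$ such that every component of $H-K$ has at most $r/2$ vertices. We claim that $|K|\ge r/8$. Otherwise, after deleting the edges $K$ from $J$, some node is still adjacent to more than $7/8$ of the opposite side. Its component then has more than $7r/8-r/8$ edges, a contradiction.

Consider the face of $P^*(G)$ on which $x_{uv}=0$ whenever $u\in P_e$, $v\in P_{e'}$, and $e\ne e'$ are nonadjacent in $H$. By Proposition 1(b), at every vertex of this face the selected vertices are joined exactly as in $H$. By Proposition 1(c), every selection occurs.

For distinct $e,e'\in K$, $u\in P_e$, and $v\in P_{e'}$, the variable $x_{uv}$ therefore indicates that both $u$ and $v$ are selected. The sum $\sum_{v\in P_{e'}}x_{uv}$ indicates that $u$ is selected. Write the selected position on each path $P_e$, $e\in K$, in binary. This gives a vector $y\in\{0,1\}^{\beta|K|}$, and every product $y_iy_j$ is a linear function of $x$. So the face maps linearly onto $\operatorname{COR}(\beta|K|)$. Finally, $|K|=\Omega(\sqrt k)$ and $\beta=\Omega(\log(2+\min\{n,k\}/\sqrt k))$. ∎

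**Corollary 2.** *For $\sqrt k\le n\le k^{O(1)}$, the largest value of $\operatorname{xc}(P^*(G))$ over graphs with at most $n$ vertices and $\operatorname{fill}(G)\le k$ is $(2+n/\sqrt k)^{\Theta(\sqrt k)}$. In particular, it is $2^{\Theta(n)}$ for $k=n^2$ and $2^{\Theta(\sqrt k\log k)}$ for $k=n$.*

The lower bounds also apply to the full chordal completion polytope, of which $P^*(G)$ is a face.

## 6. Complexity of Exact Solution

Call a constraint satisfaction instance *sparse* if each constraint has at most three variables and each variable occurs in exactly three constraints. The constraints may be arbitrary relations. By the usual copying of variables, a 3-SAT formula becomes a sparse instance of linear size.

**Theorem 4.** *Take a sparse instance with $N$ variables and domain size $D$, and an integer $b$ with $8\le D^b\le N^{1/20}$. In time $2^{O(N/b)}$ one can compute a graph $G$ with $O(D^bN/b)$ vertices and an integer $k=O((N/b)^2)$ such that the instance is satisfiable if and only if $\operatorname{fill}(G)\le k$.*

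The proof is in §A.2. Choose $b$ as large as possible. An algorithm for the MCCP with running time $2^{o(\sqrt k\log k)}n^{O(1)}$ would then solve sparse instances in time $D^{o(N)}$ for all domain sizes up to $N^{1/20}$. One with running time $2^{O(\sqrt k)}n^{O(1)}$ would solve 3-SAT with $N$ clauses in time $2^{O(N/\log N)}$.

## 7. Conclusion

Unless $\mathrm P=\mathrm{NP}$, no polynomial-time ordering method keeps the fill, the factor size, or the operation count within a constant factor of optimal. Exact linear descriptions of the minimum completions have worst-case size $(2+n/\sqrt k)^{\Theta(\sqrt k)}$ for $\sqrt k\le n\le k^{O(1)}$. We have not determined whether the number of added edges can be approximated within a polylogarithmic factor on general graphs, or whether some algorithm achieves the exponent $o(\sqrt k\log k)$.

# Supplement: Proofs of Statements

## A.1. Additional Proofs for Section 5

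*Proof of Proposition 1.* Let $\psi(m)$ be the minimum, over binary trees with $m$ nodes, of the sum of the sizes of all rooted subtrees, with $\psi(0)=0$. Adding or deleting a leaf shows that $0\le\psi(m)-\psi(m-1)\le m$.

For each edge $e$, each end $c$ of $e$, and $j=1,\dots,\ell$, add $2(\ell-\psi(j)+\psi(j-1))$ *auxiliary* labels with the single condition $z(c,e)\ge j$. Exactly $2\ell z(c,e)-2\psi(z(c,e))$ of the auxiliary labels of $(c,e)$ are active. They are not counted in $\operatorname{act}(z)$. Each edge now appears in at most $L$ labels, and each node has at most $\Delta L\le\rho/2$ labels.

*Construction.* The graph $G$ has the following parts.

1. A clique $R=R_0\cup\dots\cup R_7$ of *hubs*, with $\rho$ hubs in each $R_i$.
2. For each node $c$ of color $i$, a clique $K_c$ with $t$ vertices, completely joined to $R\setminus R_i$.
3. For each edge $e=cc'$, a path $P_e$ with $\ell+1$ vertices. One end is joined to all of $K_c$ and the other to all of $K_{c'}$.

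Assign distinct hubs of $R_i$ to the labels of each node $c$ of color $i$. Different nodes may use the same hub. For each condition $z(c,e)\ge j$ of a label, join its hub to the $j$th vertex of $P_e$ counted from $K_c$. The ends of $e$ have different colors, so each hub has at most one neighbor on $P_e$.

Keeping this property, add edges from $P_e$ to $R_0$ until each inner vertex has $2t$ hub neighbors and each end vertex has $t+1$. This is possible because $L\le t$ and $2t(\ell+1)\le\rho$. Every subpath $I$ of $P_e$ then satisfies
$$|N_G(I)|=2t|I|+2 . \tag{4}$$

Suppose an ordering lists a subpath $I$ with $m$ vertices before $N_G(I)$. The sets $T(v)$, $v\in I$, are then subpaths that form the rooted subtrees of a binary tree, and every tree shape can occur. By (4), the least possible value of $\sum_{v\in I}\delta_\sigma(v)$ is $2t\psi(m)+2m$.

*Canonical orderings.* Given a splitting $z$, select on each $P_e$ the vertex that leaves $z(c,e)$ vertices on the side of $c$. First list the subpaths on the two sides of the selected vertices, each in an optimal order. Then list the cliques $K_c$. At this point the selected vertices induce the line graph of $J$, and each is adjacent to all hubs. List them in an optimal order for the line graph, and finish with $R$.

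Let $a_c$ be the number of active labels of $c$, including auxiliary ones. The resulting graph has four kinds of edges:

* (i) $\binom{8\rho}2+\nu\binom t2$ edges inside $R$ and inside the cliques $K_c$;
* (ii) $t(7\rho+a_c)$ edges between $K_c$ and $R$, for each node $c$;
* (iii) for each edge $e=cc'$, exactly
$$m_e=2\ell+2t\psi(z(c,e))+2t\psi(z(c',e))+2t+8\rho$$
edges that meet $P_e$ and no other path;
* (iv) $\Phi$ edges between different paths.

The auxiliary labels cancel the terms in $\psi$, so the total is $M_0+t\operatorname{act}(z)$.

*Arbitrary orderings.* By (F2), it suffices to consider an ordering $\sigma$ that ends with $R$. Let $v_c$ be the first vertex of $K_c$, and put $T_c=T(v_c)$. Every vertex of $K_c$ is adjacent in $G_\sigma$ to all of $N_G(T_c)\setminus K_c$.

Call $c$ *bad* if $T_c$ meets the clique of another node, and *good* otherwise. If $c$ is bad, then $T_c$ meets the clique of a neighbor of $c$ in $J$. That neighbor has a different color, so $R\subseteq N_G(T_c)$. If $c$ is good, then $T_c$ consists of $v_c$ and an initial subpath $I(c,e)$, possibly empty, of each path at $c$.

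Suppose both ends of $e=cc'$ are good. Then $I(c,e)$ and $I(c',e)$ do not cover $P_e$. Otherwise $T_c\cup T_{c'}$ would be connected, and the node with the later first vertex would be bad. Let $u(c,e)\in N_G(T_c)$ be the vertex of $P_e$ that follows $I(c,e)$.

Call $e$ *regular* if both ends are good and $u(c,e)=u(c',e)$. This vertex is then the selected vertex of $P_e$. Define $z(c,e)=|I(c,e)|$ on regular edges, and extend $z$ arbitrarily to the others. We compare $G_\sigma$ with the canonical graph for $z$, kind by kind.

* (i) The counts agree.
* (ii) A bad node has $8t\rho$ such edges, a surplus of at least $t\rho/2$. For a good node $c$, the set $N_G(T_c)$ contains $R\setminus R_i$, where $i$ is the color of $c$. It also contains the hub of every label of $c$ that is activated by a regular edge. The total deficit is thus at most $tL$ per irregular edge.
* (iii) If $e$ is regular, both of its subpaths precede their neighbors, and its selected vertex is adjacent to $K_c\cup K_{c'}\cup R$. This gives at least $m_e$ edges. If $e$ is irregular and both ends are good, then $u(c,e)$ and $u(c',e)$ together have at least $14\rho$ edges to hubs. In all cases, $m_e\le8\rho+6t\ell^2$.
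* (iv) Selected vertices of regular edges at a common node $c$ lie in the clique $N_G(T_c)$. Take the chordal graph induced by the selected vertices, and add a universal vertex for each irregular edge. This gives a chordal supergraph of the line graph of $J$. The deficit is thus at most $r$ per irregular edge.

Let there be $b$ bad nodes and $g$ irregular edges with two good ends. There are at most $\Delta b$ other irregular edges. Since $tL+8\rho+6t\ell^2+r\le9\rho$, we obtain
$$|E(G_\sigma)|-M_0-t\operatorname{act}(z)\ \ge\ \frac{bt\rho}{2}+14\rho g-9\rho(g+\Delta b)\ =\ \frac{b\rho L}{2}+5\rho g .$$
This proves the formula in (a). The size bound follows from $r\le\rho$, $tL\le\rho$, and $\operatorname{act}(z)\le rL$.

For a minimum completion we must have $b=g=0$, with equality in each comparison. So there are exactly $\Phi$ edges of kind (iv), all between selected vertices, which proves (b). If the instance has no labels, then $\operatorname{act}(z)=0$ for all $z$. Every canonical ordering is then optimal, which proves (c). ∎

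## A.2. Additional Proofs for Section 6

*Proof of Theorem 4.* We combine variables into blocks, as is usual for such reductions (Lokshtanov et al. 2018). Put $w=D^b$, $\ell=w-1$, and $q=w^6$.

*Nodes and blocks.* A constraint shares variables with at most six others. Color the constraints with seven colors so that those sharing a variable have different colors. Divide each color class into at most $q$ nonempty groups of size at most $\lceil3N/q\rceil$. The groups are the nodes of $J$.

Each variable determines three nodes of distinct colors. Divide the variables with the same triple into *blocks* of size $b$, with at most one smaller block per triple. Let $B$ be the number of blocks. Since $q^3=O(N/b)$, we have $B=O(N/b)$, and each node is used by $O(N/(qb))$ blocks. For each block, fix a surjection from the *values* $\{0,\dots,\ell\}$ onto its assignments.

*Consistency labels.* For a block with nodes $c_0,c_1,c_2$, create six edges $e_0,\dots,e_5$, where $e_i$ joins $c_i$ to $c_{i+1}$. Node indices are taken modulo 3 and edge indices modulo 6. For each $i$, take $\mu=3bw^3+1$ copies of the labels of Example 1 for the edges $e_i,e_{i+1}$ at $c_{i+1}$. The number of these labels that are active is
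$$\mu\sum_{i=0}^5\max\{z(c_{i+1},e_i),\,z(c_{i+1},e_{i+1})\}\ \ge\ 3\ell\mu ,$$
since the twelve numbers involved sum to $6\ell$.

Call the block *consistent* if equality holds. Otherwise the excess is at least $\mu$. Consistency means that, for some value $a$, we have $z(c_i,e_i)=a$ for even $i$ and $z(c_i,e_i)=\ell-a$ for odd $i$. At node $c_i$, let $e^+$ be the edge of even index among $e_i,e_{i+3}$, and let $e^-$ be the other.

*Constraint labels.* A constraint in group $c$ involves at most three blocks. For each tuple of values of these blocks that satisfies the constraint, create one label at $c$. For each block with value $a$ in the tuple, the label has the conditions
$$z(c,e^+)\ge a+1\qquad\text{and}\qquad z(c,e^-)\ge\ell-a+1 .$$
Conditions with threshold $\ell+1$ are omitted. If the blocks are consistent, the label is inactive exactly when their values equal the tuple.

*Correctness.* Let there be $m$ constraints and $A$ constraint labels. Each block is involved in at most $3bw^3=\mu-1$ constraint labels. Suppose that $z$ has $i$ inconsistent blocks, and that $v$ of the constraints with only consistent blocks are violated. Then
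$$\operatorname{act}(z)\ge3\ell\mu B+\mu i+A-(m-v)-(\mu-1)i=A_0+i+v,$$
where $A_0=3\ell\mu B+A-m$. A satisfying assignment gives a splitting with $\operatorname{act}(z)=A_0$. Hence $\min_z\operatorname{act}(z)\le A_0$ if and only if the instance is satisfiable. Take $G$ from Proposition 1, and put $k=M_0+tA_0-|E(G)|$.

*Size.* We have $r=6B=O(N/b)$, $\nu\le7q$, $\Delta=O(N/(qb))$, and $L_0\le2\ell\mu+3bw^3\le q$. So $\rho$ and $\nu t$ are $O(N/b)$, which gives the stated bounds on $|V(G)|$ and $k$. The number $\Phi$ can be computed in time $2^{O(r)}$ by applying the algorithm of Theorem 2, with parameter $r^2$, to each component of the line graph. All other steps take polynomial time. ∎
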